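\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title[Free deformations and the first \(L^2\)-cohomology]{Free deformations and the first \(L^2\)-cohomology of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
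\subjclass[2020]{Primary 46L10; Secondary 46L54, 20F67}
\keywords{Algebraic derivation, affiliated operator, \(L^2\)-Betti number, free deformation, McDuff factor}

\begin{document}

\begin{abstract}
Let \(M\) be a Connes-embeddable tracial von Neumann algebra. We show that
a densely defined derivation which is tangent to a deformation of \(M\) by
free semicircular noise extends to a derivation
\(M\to\Aff(M\bar\otimes M^{\op})\). This strengthens the recent extension
theorem for semicircular generators of free group factors, and it applies
to every \(\ell^2\)-cocycle with finite second moment on a finitely
generated hyperlinear group. In particular, the first Connes--Shlyakhtenko
\(L^2\)-Betti number is infinite for the factors of hyperlinear icc
hyperbolic groups of conformal dimension less than two. In the opposite
direction, we prove that this number is zero for the hyperfinite
\(\mathrm{II}_1\) factor and for every McDuff factor.
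\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Connes and Shlyakhtenko \cite{CS} attached \(L^2\)-Betti numbers to tracial
\(*\)-algebras, and Thom \cite{Thom} expressed the first of them through
derivations. Let \((M,\tau)\) be a tracial von Neumann algebra with
separable predual, and write
\[
 N=M\bar\otimes M^{\op},\qquad E=\Aff(N),\qquad
 L_a=a\otimes1,\qquad R_a=1\otimes a^{\op}.
\]
A \emph{derivation} of a subalgebra \(\cA\subset M\) is a linear map
\(\delta:\cA\to E\) with \(\delta(ab)=L_a\delta(b)+R_b\delta(a)\). No
continuity is assumed. Derivations form a right \(E\)-module, and the inner
ones are the maps \(\delta_\xi(a)=(L_a-R_a)\xi\) with \(\xi\in E\). The
number \(\beta_1^{(2)}(M)\) is the dimension of the quotient
\(H^1(M,E)\). Thom asked which derivations of a group algebra
\(\C\Gamma\) extend to \(L\Gamma\) \cite[Section~4.2]{Thom}.

Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} recently proved that if
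\(M\) is generated by a free semicircular family \(s_1,\dots,s_n\), with
\(n\ge2\), then every derivation of \(\C\langle s_1,\dots,s_n\rangle\)
extends to \(M\). They also proved the following dichotomy
\cite[Theorem~5.1]{HKSY}:
\begin{equation}\label{eq:dichotomy}
 \text{if a \(\mathrm{II}_1\) factor \(M\) has an outer derivation, then }
 \beta_1^{(2)}(M)=\infty .
\end{equation}
Hence \(\beta_1^{(2)}(L\F_n)=\infty\). We prove a general extension
theorem of which theirs is a special case, and we show that the other
alternative in the dichotomy also occurs.

Call a tracial von Neumann algebra \emph{embeddable} if it has a
trace-preserving embedding into an ultrapower of the hyperfinite
\(\mathrm{II}_1\) factor \(\cR\). Free products of embeddable algebras are
embeddable \cite{BDJ}. If \(s\) is a standard semicircular element free
from \(M\), the formula \((a\otimes b^{\op})\#s=asb\) extends to an
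isometry on \(L^2(N)\). Let \(\cA\subset M\) be a weakly dense unital
\(*\)-subalgebra. We call a derivation \(\delta:\cA\to L^2(N)\)
\emph{freely integrable} if there are positive numbers \(t_j\to0\),
embeddable tracial algebras \(M_j\supset M\), and trace-preserving unital
\(*\)-homomorphisms \(\alpha_j:M\to M_j*W^*(s)\) such that
\begin{equation}\label{eq:tangent}
 \big\|t_j^{-1}(\alpha_j(a)-a)-\delta(a)\#s\big\|_2\longrightarrow0
 \qquad(a\in\cA).
\end{equation}
The algebra \(\cA\) need not be countably generated.

\begin{theorem}\label{thm:main}
Let \(\delta_1,\dots,\delta_m:\cA\to L^2(N)\) be freely integrable
derivations, and let \(\eta_1,\dots,\eta_m\in E\). Then
\(a\mapsto\sum_i\delta_i(a)\eta_i\) extends to a derivation \(M\to E\).
\end{theorem}

This gives new information already for free group factors. The extension
can be prescribed on the whole Sobolev algebra, and not only on
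polynomials.

\begin{corollary}\label{cor:free}
\textup{(i)} Let \(M=Q*W^*(s_1,\dots,s_n)\), where \(Q\) is embeddable and
the \(s_i\) are free standard semicirculars. Let \(\overline{\partial_i}\)
be the \(L^2\)-closure of the free difference quotient in \(s_i\) relative
to \(Q\). For every \(\eta\in E^n\) there is a derivation
\(\delta:M\to E\) with
\[
 \delta(a)=\sum_i\overline{\partial_i}(a)\,\eta_i
 \qquad\text{for all }a\in M\cap\bigcap_i\operatorname{dom}\overline{\partial_i}.
\]
\textup{(ii)} Let \(M=Q_1*Q_2\), with \(Q_1,Q_2\) embeddable. For all
\(\xi_1,\xi_2\in E\) there is a derivation of \(M\) which equals
\(\delta_{\xi_i}\) on \(Q_i\).
\end{corollary}

Theorem~1.1 of \cite{HKSY} is part (i) with \(Q=\C\) and \(a\) a
polynomial. Our main application is to Thom's question. Let \(\Gamma\) be
a finitely generated group with word length \(|\cdot|\). A cocycle
\(c:\Gamma\to\ell^2\Gamma\), that is, a map with
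\(c_{gg'}=c_g+\lambda_gc_{g'}\), defines the derivation
\[
 \delta_c(u_g)=\sum_{h\in\Gamma}c_g(h)\,u_h\otimes u_{h^{-1}g}^{\op}
\]
of \(\C\Gamma\). We say that \(c\) has \emph{finite second moment} if
\(\sum_h|c_g(h)|^2|h|^2<\infty\) for every generator \(g\). The group is
\emph{hyperlinear} if \(L\Gamma\) is embeddable.

\begin{theorem}\label{thm:cocycle}
Let \(\Gamma\) be finitely generated and hyperlinear. If a cocycle
\(c:\Gamma\to\ell^2\Gamma\) has finite second moment, then \(\delta_c\)
extends to a derivation \(L\Gamma\to E\).
\end{theorem}

\begin{corollary}\label{cor:groups}
Let \(\Gamma\) be finitely generated and hyperlinear.

\textup{(i)} Suppose that \(\Gamma\) has a finite presentation with Fox
Jacobian \(J\), and that the spectral measure \(\mu\) of \(J^*J\) over
\(L\Gamma\) satisfies \(\int_{(0,\infty)}x^{-1}\,d\mu(x)<\infty\). Then
every derivation \(\C\Gamma\to E\) extends to \(L\Gamma\). In particular,
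\(\beta_1^{(2)}(L\Gamma)\ge\beta_1^{(2)}(\Gamma)\).

\textup{(ii)} If \(\Gamma\) is icc and nonamenable, and some cocycle with
finite second moment is not a coboundary, then
\(\beta_1^{(2)}(L\Gamma)=\infty\).

\textup{(iii)} If \(\Gamma\) is icc and hyperbolic, and its boundary has
Ahlfors regular conformal dimension less than \(2\), then
\(\beta_1^{(2)}(L\Gamma)=\infty\).
\end{corollary}

The integral in (i) is finite whenever \(J^*J\) has a spectral gap above
zero. For an example of (iii), take a torsion-free subgroup of finite index
in the graph product of copies of \(\mathbb Z/q\) over a \(p\)-cycle, where
\(q\ge3\) and \(p\ge q+2\). This group is residually finite, and its
conformal dimension is
\(1+\log(q-1)/\operatorname{arccosh}(\frac{p-2}2)<2\) by \cite{Bourdon}.

Connes and Shlyakhtenko proved that \(\beta_1^{(2)}(M)=0\) when \(M\) has
diffuse center \cite{CS}. As far as we know, no \(\mathrm{II}_1\) factor
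was known to have this property. Even for \(\cR\), vanishing was known only
for continuous derivations \cite{AK,PV}.

\begin{theorem}\label{thm:vanishing}
Let \(Q\bar\otimes\cR\) be a von Neumann subalgebra of \(M\). Then every
derivation \(Q\bar\otimes\cR\to E\) is inner. In particular,
\(\beta_1^{(2)}(M)=0\) for \(M=\cR\) and for every McDuff factor \(M\).
\end{theorem}

Thus the algebraic invariant, unlike its continuous version, distinguishes
\(\mathrm{II}_1\) factors. Theorem~\ref{thm:vanishing} also shows that the
inner derivations in Corollary~\ref{cor:free}(ii) may be replaced by
arbitrary derivations \(Q_i\to E\) when both \(Q_i\) are McDuff.

The closest earlier results combine \cite[Proposition~6.1]{HKSY} with lower
bounds for the free entropy dimension \(\delta_0\). That proposition bounds
from below, by \(\delta_0(X)\), the dimension of the module of values of
derivations at a finite generating tuple \(X\). It does not in general say
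which derivations extend. Lower bounds for \(\delta_0\) are known for
amalgamated products over hyperfinite algebras \cite{BDJ}. They were
derived from deformations as in \eqref{eq:tangent} by Shlyakhtenko
\cite{Shl} and Dabrowski \cite{Dab}, who used free stochastic equations
following a suggestion of Guionnet. The theorem on groups in \cite{Shl}
concerns finitely supported cocycles. These are all coboundaries when the
group is one-ended, as in the example above. For a general cocycle,
Dabrowski showed that the existence of the deformation is equivalent to the
non-explosion of a Markov chain \cite[Corollary~41]{Dab}.

Our proof of Theorem~\ref{thm:main} uses the packing lemma of \cite{HKSY}
and their use of self-injectivity. The new step, in
Section~\ref{sec:relations}, is to apply the lemma after magnifying a small
neighborhood of one microstate. This detects individual tangent directions
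instead of counting dimensions. Section~\ref{sec:extension} completes the
proof. Section~\ref{sec:cocycles} constructs the deformation under the
moment condition. Section~\ref{sec:vanishing}, which is independent of the
others, proves Theorem~\ref{thm:vanishing}. We have not been able to remove
either the moment condition or embeddability. In particular, we do not
decide whether \(\beta_1^{(2)}(L\Gamma)\ge\beta_1^{(2)}(\Gamma)\) for
every group.

\section{Differentiated relations along a deformation}\label{sec:relations}

We use the following estimate \cite[Lemma~2.1]{HKSY}. Its constant does not
depend on the dimensions or on the coefficients of the polynomial.

\begin{lemma}\label{lem:pack}
Given \(p\) and \(r\ge1\), there is a constant \(C\) with the following
property. Let \(\Phi:\R^a\times\R^m\to\R\) be a polynomial of degree at
most \(p\), where \(a\ge1\), and let \(0<\eps<1\). Every
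\(\eps\)-separated set of pairs \((\sigma,\nabla_\sigma\Phi(\sigma,u))\)
with
\[
 |\sigma|,\ |u|,\ |\nabla_\sigma\Phi(\sigma,u)|\le r,\qquad
 |\nabla_u\Phi(\sigma,u)|\le r\eps
\]
has at most \(C^{a+m}\eps^{-a}\) elements.
\end{lemma}

Let \(X\in M_{\sa}^n\) and \(Y\in M_{\sa}^q\), and let \(P\) be a column of
\(\ell\) self-adjoint noncommutative polynomials with \(P(X,Y)=0\). The
free difference quotients of \(P\) at \((X,Y)\) form a matrix
\([\,A\ B\,]\), with \(A\in M_{\ell,n}(N)\) corresponding to \(X\) and
\(B\in M_{\ell,q}(N)\) to \(Y\). Let \(e\in M_\ell(N)\) be the kernel
projection of \(BB^*\). Matrix traces over \(N\) are unnormalized.

\begin{proposition}\label{prop:relations}
If \(\delta:\cA\to L^2(N)\) is freely integrable and \(X\in\cA_{\sa}^n\),
then \(eA\,\delta(X)=0\).
\end{proposition}

\begin{proof}
Put \(\Theta=\delta(X)\in L^2(N)^n\) and suppose that \(eA\Theta\ne0\).
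There are \(b,\gamma\in(0,1)\) such that every column \(Z\) sufficiently
close to \(eA\Theta\) in \(L^2\) satisfies
\begin{equation}\label{eq:mass}
 \tau_N\big(1_{(2\gamma,\infty)}(|Z|)\big)>b .
\end{equation}
Fix \(K\) larger than the norms of the entries of \(X,Y\), and let
\(\eps>0\) be small. The constants \(r,C,C_0,C_1\) below do not depend on
\(\eps\) or on the matrix size.

\smallskip\noindent\emph{Choices in the von Neumann algebra.}
The column \(\Theta\#s\) is self-adjoint by \eqref{eq:tangent}. We can
therefore choose \(\Theta_0\) with \(\|\Theta_0-\Theta\|_2<\eps\) whose
entries are finite sums of tensors
\(a\otimes c^{\op}+c^*\otimes(a^*)^{\op}\). The maps \(\alpha_j\) are
isometric on \(L^2(M)\) and converge to the inclusion on \(\cA\). Hence
\(\alpha_j\otimes\alpha_j^{\op}\) converges pointwise to the inclusion on
\(L^2(N)\). Fix \(j\) so that \(\alpha=\alpha_j\) and \(t=t_j\) satisfy
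\[
 \|t^{-1}(\alpha(X)-X)-\Theta_0\#s\|_2<2\eps,\qquad
 \|(\alpha\otimes\alpha^{\op})(A^*e)-A^*e\|_2<\eps^2 .
\]
Next choose a continuous \(f:[0,\infty)\to[0,1]\), with \(f(0)=1\) and
support in \([0,t^2\eps^2]\), such that \(F=f(BB^*)\) satisfies
\(\|(F-e)A\|_2<\eps^2\) and \(\|(F-e)A\Theta\|_2<\eps\). Then
\[
 \|(\alpha\otimes\alpha^{\op})(A^*F)-A^*F\|_2<3\eps^2,\qquad
 \|FA\Theta_0-eA\Theta\|_2<(1+\|A\|)\eps .
\]
In particular, \(Z=FA\Theta_0\) satisfies \eqref{eq:mass} when \(\eps\) is
small.

\smallskip\noindent\emph{Matrix models.}
Let \(H_k=M_k(\C)_{\sa}\), with the inner product given by the normalized
trace, and put \(D=k^2\). Approximate \(\alpha(X,Y)\) in \(L^2\) by
\(\kappa(h(V,s))\). Here \(V\) is a finite self-adjoint tuple in \(M_j\),
\(h\) is a tuple of self-adjoint polynomials, and \(\kappa\) is truncation
to \([-K,K]\). We include in \(V\) the entries of \(X,Y\) and the real and
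imaginary parts of the tensor factors of \(\Theta_0\). Since \(M_j\) is
embeddable, \(V\) has uniformly bounded microstates \(v\) along a sequence
of sizes \(k\to\infty\). Let \(x,y\) be the entries of \(v\) that
correspond to \(X,Y\); we may take them of norm at most \(K\). Let
\(G\in H_k\) be a GUE matrix with covariance \(D^{-1}I\), and put
\((x',y')=\kappa(h(v,G))\). The law of \((v,G)\) converges in probability
to that of \((V,s)\), and \(\|G\|\le3\) with probability tending to one
\cite[Theorems~5.4.5 and~5.5.1]{AGZ}.

Let \([\,A_k\ B_k\,]\) and \([\,A_k'\ B_k'\,]\) be the real derivatives of
\(P\) at \((x,y)\) and at \((x',y')\). Put \(F_k=f(B_kB_k^*)\) and
\(F_k'=f(B_k'B_k'^*)\). Let \(\Theta_k:H_k\to H_k^n\) be the map obtained
by substituting \(v\) in \(\Theta_0\). The complexifications of these maps
are built from left and right multiplications, and the operator
\(z\mapsto azc\) on \(M_k(\C)\) has normalized trace \(\tr(a)\tr(c)\).
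Their joint normalized traces therefore converge to the corresponding
traces in the tensor square of \(M_j*W^*(s)\). Here \(f\) is handled by
uniform polynomial approximation.

Suppose that the approximation of \(\alpha(X,Y)\) is close enough and that
\(k\) is large. Write \(\xi=t^{-1}(x'-x)\). Then, on an event \(\Omega\)
of probability at least \(1/2\),
\begin{gather}
 |P(x',y')|\le t\eps,\qquad |\xi-\Theta_kG|\le2\eps,\qquad
 |\xi|\le\|\Theta\|_2+3,\label{eq:good}\\
 \|A_k'^*F_k'-A_k^*F_k\|_{\mathrm{HS}}^2\le9\eps^4D .\label{eq:hs}
\end{gather}
The map \(T=F_kA_k\) is deterministic, and \(\|T\|\le C_0\). By
\eqref{eq:mass}, the map \(T\Theta_k\) has at least \(bD\) singular values
that are at least \(\gamma\).

\smallskip\noindent\emph{Many separated pairs.}
Put \(\sigma=T\xi\in H_k^\ell\). On \(\Omega\), this vector is within
\(2C_0\eps\) of the Gaussian vector \(T\Theta_kG\). Project onto the first
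\(m=\lceil bD\rceil\) singular directions. The projected Gaussian has
density at most \((D/2\pi\gamma^2)^{m/2}\), and the unit ball of \(\R^m\)
has volume at most \((6\pi/m)^{m/2}\). For small \(\eps\), it follows that
the part of \(\Omega\) on which \(\sigma\) lies in a given \(\eps\)-ball
has probability at most \((C_1\eps)^{bD}\). Thus \(\sigma\) takes at least
\(\frac12(C_1\eps)^{-bD}\) values on \(\Omega\) that are
\(\eps\)-separated.

Fix an outcome in \(\Omega\) for each of these values. By \eqref{eq:hs},
the operator \(A_k'^*F_k'-T^*\) has at most \(9\eps^2D\le bD/2\) singular
values larger than \(\eps\). It therefore has norm at most \(\eps\) on a
subspace \(\Lambda\subset H_k^\ell\) of dimension at least
\((\ell-b/2)D\). The unit ball of \(\Lambda\) contains at least
\(\eps^{-(\ell-b/2)D}\) points \(\lambda\) that are \(\eps\)-separated.
In total we obtain at least
\begin{equation}\label{eq:count}
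 \tfrac12C_1^{-bD}\eps^{-(\ell+b/2)D}
\end{equation}
pairs \((\sigma,\lambda)\), and these pairs are \(\eps\)-separated.

\smallskip\noindent\emph{The upper bound.}
Consider the real polynomial
\[
 \Phi(\sigma;\xi,y',w,\lambda)
 =t^{-1}\langle w,P(x+t\xi,y')\rangle+\langle\lambda,\sigma-T\xi\rangle ,
\]
with \(\sigma\in H_k^\ell\) and with \(u=(\xi,y',w,\lambda)\) in
\(H_k^{n+q+2\ell}\). Evaluate it at one of our pairs, using the
corresponding \(\xi,y'\) and \(w=F_k'\lambda\). Then
\(\nabla_\sigma\Phi=\lambda\) and \(\nabla_\lambda\Phi=0\), while
\[
 \nabla_\xi\Phi=(A_k'^*F_k'-T^*)\lambda,\qquad
 \nabla_{y'}\Phi=t^{-1}B_k'^*F_k'\lambda,\qquad
 \nabla_w\Phi=t^{-1}P(x',y').
\]
Each of these three vectors has norm at most \(\eps\), by the choice of
\(\Lambda\), the support of \(f\), and \eqref{eq:good}, respectively. The
norms of \(\sigma,u,\lambda\) are at most a constant \(r\ge2\), and the
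degree of \(\Phi\) is bounded in terms of \(P\). By Lemma~\ref{lem:pack},
the number \eqref{eq:count} is at most \(C^{(3\ell+n+q)D}\eps^{-\ell D}\).
Taking \(D\)th roots and letting \(k\to\infty\), we get
\(\eps^{-b/2}\le C_1^bC^{3\ell+n+q}\). This is false for small \(\eps\).
\end{proof}

\section{The extension theorem and free products}\label{sec:extension}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We follow the algebraic argument of \cite[Section~4]{HKSY}. Put
\(\delta=\sum_i\delta_i(\cdot)\eta_i\). Let \(\mathcal K\) be the left
\(E\)-module with generators \(dz\), \(z\in M_{\sa}\), whose defining
relations are the differentiated forms of all self-adjoint polynomial
identities among elements of \(M_{\sa}\). A left \(E\)-linear map
\(\varphi:\mathcal K\to E\) defines a derivation of \(M\) by
\(z\mapsto\varphi(dz)\).

Suppose that \(\sum_ib_i\,dx_i=0\) in \(\mathcal K\), where
\(x_i\in\cA_{\sa}\). This equality is a left linear combination of the
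differentiated forms of finitely many identities \(P(X,Y)=0\). Here \(X\)
lists the \(x_i\) and the other letters from \(\cA\), and \(Y\) lists the
remaining letters. Proposition~\ref{prop:relations} gives
\(eA\delta(X)=0\). The Moore--Penrose inverse \(B^\dagger\) satisfies
\(BB^\dagger=1-e\). Hence the values
\[
 dX=\delta(X),\qquad dY=-B^\dagger A\delta(X)
\]
solve \(A\,dX+B\,dY=0\), and so \(\sum_ib_i\delta(x_i)=0\). Thus
\(dx\mapsto\delta(x)\) is well defined on the submodule generated by
\(d\cA_{\sa}\). It extends to \(\mathcal K\) because \(E\) is
self-injective \cite[Theorem~3.1]{Thom}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let \(\alpha_t:M\to M*W^*(s)\) be a family of trace-preserving embeddings.
The elements \(a\in M\) for which \(t^{-1}(\alpha_t(a)-a)\) converges to a
vector of \(L^2(N)\#s\) as \(t\to0\) form a \(*\)-subalgebra, by the
product rule, and the limit defines a derivation on it. We apply this to
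two standard deformations; compare \cite{IPP,Shl}.

(i) For each \(i\), let \(\alpha_t\) rotate the pair \((s_i,s)\) by the
angle \(t\) and fix \(Q\) and the other generators. If \(a\) is a
polynomial in \(Q,s_1,\dots,s_n\), then
\(\frac d{dt}\alpha_t(a)=\alpha_t(\partial_i(a)\#s)\). Hence
\(\|\alpha_t(a)-a\|_2\le|t|\,\|\partial_i(a)\|_2\). By approximation in
the graph norm, the derivative at zero exists and equals
\(\overline{\partial_i}(a)\#s\) for every
\(a\in\operatorname{dom}\overline{\partial_i}\). Apply
Theorem~\ref{thm:main} on the intersection of the \(n\) subalgebras
described above.

(ii) The algebras \(Q_1\) and \(\exp(its)Q_2\exp(-its)\) are free. So there
is an embedding \(\alpha_t\) which is the identity on \(Q_1\) and is
conjugation by \(\exp(its)\) on \(Q_2\). Its derivative vanishes on \(Q_1\)
and equals \(-i(L_a-R_a)\) at \(a\in Q_2\). Multiply this derivation on the
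right by \(i(\xi_2-\xi_1)\), extend it to \(M\), and add
\(\delta_{\xi_1}\).
\end{proof}

\section{Deformations from group cocycles}\label{sec:cocycles}

In this section \(M=L\Gamma\). Fix a finite symmetric generating set
\(\Sigma\). For a real-valued cocycle \(c\), put \(\psi(g)=\|c_g\|^2\).

\begin{proposition}\label{prop:integrable}
If \(\Gamma\) is hyperlinear and the real-valued cocycle \(c\) has finite
second moment, then \(i\delta_c\) is freely integrable on \(\C\Gamma\).
\end{proposition}

We first construct a deformation in an ultraproduct. It is obtained by
iterating a discrete version of the Gaussian deformation \cite{PS} in
amalgamated free products, in the manner of \cite{Sau}. This part needs no
moment condition; another construction of such dilations is given in
\cite{DabPath}. We then show that the deformation stays in the algebra
generated by \(M\) and the noise.

\begin{proof}
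\emph{Exact discrete steps.}
Let \(\cB=L^\infty(\{\pm1\}^\Gamma)\rtimes\Gamma\). Its coordinate
functions are \(\zeta_h=u_h\zeta u_h^*\), where \(\zeta=\zeta_e\). Fix
\(n\ge1\), and put \(\eps=n^{-1/2}\) and
\(\theta_g=\sum_hc_g(h)\zeta_h\). By the cocycle identity,
\(u_g\mapsto\exp(i\eps\theta_g)u_g\) defines a trace-preserving embedding
\(\pi:M\to\cB\). We have \(\theta_gu_g=\delta_c(u_g)\#\zeta\), and
\(\|\theta_g\|_4^4\le3\psi(g)^2\). Moreover \(E_M\pi(u_g)=\kappa_gu_g\),
where
\[
 \kappa_g=\tau(\cos\eps\theta_g)=1-\tfrac12\eps^2\psi(g)+O(\eps^4),\qquad
 1-\kappa_g\le\tfrac12\eps^2\psi(g).
\]

Put \(M^{(0)}=M\) and \(\pi_0=\mathrm{id}\). Inductively, let
\(M^{(l+1)}=M^{(l)}*_M\cB\), where \(M\) is embedded in \(M^{(l)}\) by
\(\pi_l\) and in \(\cB\) canonically. Let \(\pi_{l+1}\) and
\(\zeta^{(l)}\) be \(\pi\) and \(\zeta\) in the new copy of \(\cB\). Since
\(E_M(\zeta)=0\) and \(E_M(\zeta x\zeta)=\tau(x)\) for \(x\in M\),
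freeness over \(M\) gives
\begin{equation}\label{eq:covariance}
 \tau(a\zeta^{(l)})=0,\qquad
 \tau(a\zeta^{(l)}b\zeta^{(l)})=\tau(a)\tau(b)\qquad(a,b\in M^{(l)}).
\end{equation}
Thus \(\Theta\mapsto\Theta\#\zeta^{(l)}\) is an isometry from the \(L^2\)
tensor square of \(M^{(l)}\) into \(L^2(M^{(l+1)})\ominus L^2(M^{(l)})\).

Write \(U_l(g)=\pi_l(u_g)\) and
\(\Theta_l(g)=(\pi_l\otimes\pi_l^{\op})\delta_c(u_g)\). Taylor's formula
gives
\[
 \|U_{l+1}(g)-U_l(g)-i\eps\,\Theta_l(g)\#\zeta^{(l)}\|_2\le\eps^2\psi(g).
\]
Let \(l<l'\) and \(d=(l'-l)/n\). The expectation of \(U_{l'}(g)\) onto
\(M^{(l)}\) is \(\kappa_g^{l'-l}U_l(g)\), so
\(\|U_{l'}(g)-U_l(g)\|_2^2\le\min(4,d\psi(g))\). Each family
\((U_l(h))_h\) is orthonormal. Changing one tensor factor at a time, we get
\(\|\Theta_{l'}(g)-\Theta_l(g)\|_2\le\omega_g(d)\), where
\[
 \omega_g(d)=\Big(\sum_hc_g(h)^2\min(4,d\psi(h))\Big)^{1/2}
 +\Big(\sum_hc_g(h)^2\min(4,d\psi(h^{-1}g))\Big)^{1/2}.
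\]
This function is continuous and increasing, and \(\omega_g(0)=0\). Put
\(W_{l,l'}=\eps\sum_{l\le j<l'}\zeta^{(j)}\). Summing the one-step
estimates and using orthogonality of the steps, we obtain
\begin{equation}\label{eq:euler}
 \|U_{l'}(g)-U_l(g)-i\,\Theta_l(g)\#W_{l,l'}\|_2
 \le d\psi(g)+\sqrt d\,\omega_g(d).
\end{equation}

\smallskip\noindent\emph{The limiting noise.}
Let \(l<l'\le n\) and \(W=W_{l,l'}\). For even \(p\), adding one step to
\(W\) increases \(\tau(W^p)\) by at most \(C_p\eps^2(1+\tau(W^p))\),
because the first-order term vanishes. Hence \(\|W\|_p\) is bounded
independently of \(n\). We claim that for contractions
\(x_1,\dots,x_p\in M^{(l)}\), the moment \(\tau(x_1W\cdots x_pW)\) changes
by \(O_p(n^{-1/2})\) when \(W\) is replaced by a semicircular element of
variance \(d\) free from \(M^{(l)}\).

To see this, adjoin free standard semicirculars \(s_j\), and replace
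\(\zeta^{(j)}\) by \(s_j\) one at a time, starting with the largest index.
At step \(j\), all other terms lie in
\(\mathcal C=M^{(j)}*W^*(s_i:i>j)\). The algebra generated by
\(\mathcal C\) and \(M^{(j+1)}\) is \(\mathcal C*_M\cB\). Therefore
\eqref{eq:covariance} holds for \(a,b\in\mathcal C\), both for
\(\zeta^{(j)}\) and for \(s_j\). The terms of orders \(\eps\) and
\(\eps^2\) agree, and the rest is \(O_p(\eps^3)\) by H\"older's
inequality. There are at most \(n\) steps, which proves the claim.

Fix a free ultrafilter on the integers \(n\). For \(0\le t\le1\), let
\(\cM_t\) be the tracial ultraproduct of the algebras
\(M^{(\lfloor tn\rfloor)}\). Let \(\alpha_t:M\to\cM_t\) be given by the
maps \(\pi_{\lfloor tn\rfloor}\), and identify \(M\) with
\(\alpha_0(M)\). By the claim, truncating \(W_{0,\lfloor tn\rfloor}\) to
\([-3,3]\) changes it by \(o(1)\) in every \(L^p\) with \(p<\infty\). The
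truncations define \(S_t\in\cM_t\), and \(S_{t+d}-S_t\) is semicircular of
variance \(d\) and free from \(\cM_t\). Put
\(\Theta_t(g)=(\alpha_t\otimes\alpha_t^{\op})\delta_c(u_g)\). The tails of
the series for \(\delta_c(u_g)\) are uniformly small under the isometries
above, so \eqref{eq:euler} passes to the limit. For each \(g\), uniformly
in \(t\),
\begin{gather}
 \alpha_{t+d}(u_g)=\alpha_t(u_g)+i\,\Theta_t(g)\#(S_{t+d}-S_t)+o(\sqrt d)
 \quad\text{in }L^2,\label{eq:ito}\\
 E_{\cM_t}\alpha_{t+d}(u_g)=\exp(-d\psi(g)/2)\,\alpha_t(u_g).\label{eq:markov}
\end{gather}

\smallskip\noindent\emph{The noise generates the deformation.}
Let \(\cN_t=W^*(M,S_r:r\le t)\), and let \(E_t\) be the expectation onto
\(\cN_t\). Put
\[
 H_t(g)=\|\alpha_t(u_g)-E_t\alpha_t(u_g)\|_2^2,\qquad
 H_t=\max_{g\in\Sigma}H_t(g).
\]
The element \(E_t\alpha_t(u_g)\,E_t\alpha_t(u_{g'})\) is a product of
contractions in \(\cN_t\). Hence \(g\mapsto H_t(g)^{1/2}\) is subadditive,
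and \(H_t(h)\le|h|^2H_t\). For \(g\in\Sigma\), orthonormality of the
unitaries \(\alpha_t(u_h)\) gives
\begin{align*}
 \|(1-E_t\otimes E_t)\Theta_t(g)\|_2^2
 &\le\|((1-E_t)\otimes1)\Theta_t(g)\|_2^2+\|(1\otimes(1-E_t))\Theta_t(g)\|_2^2\\
 &=\sum_hc_g(h)^2\big(H_t(h)+H_t(h^{-1}g)\big)\le CH_t .
\end{align*}
The last inequality is the only use of the moment condition. Now compare
\(\alpha_{t+d}(u_g)\) with the vector
\[
 \exp(-d\psi(g)/2)\,E_t\alpha_t(u_g)
 +i\big((E_t\otimes E_t)\Theta_t(g)\big)\#(S_{t+d}-S_t)\in L^2(\cN_{t+d}).
\]
By \eqref{eq:markov}, the component of the difference in \(L^2(\cM_t)\)
has norm at most \(H_t^{1/2}\). By \eqref{eq:ito}, the orthogonal component
has norm at most \((CdH_t)^{1/2}+o(\sqrt d)\). Therefore
\[
 H_{t+d}\le(1+2Cd)H_t+o(d)
\]
uniformly in \(t\). Since \(H_0=0\), dividing \([0,t]\) into equal
intervals of length tending to zero gives \(H_t=0\). Thus
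\(\alpha_t(M)\subset\cN_t\).

Finally, the bridge \((S_r-\frac rtS_t)_{r\le t}\) is a semicircular
family orthogonal to \(S_t\), and so it is free from \(S_t\). Hence
\(\cN_t=M_t'*W^*(S_t)\), where \(M_t'\cong M*L\F_\infty\) is embeddable.
Formula \eqref{eq:ito} at time zero is \eqref{eq:tangent} for
\(i\delta_c\), with \(s=S_d/\sqrt d\) and deformation parameter
\(\sqrt d\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Apply Proposition~\ref{prop:integrable} to the real and imaginary parts of
\(c\), and then apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let \(g_1,\dots,g_n\) be the generators. The formula
\(\rho(u_g)=L_{u_g}R_{u_g}^{-1}\) defines a trace-preserving embedding
\(\rho:M\to N\). If \(\delta\) is a derivation of \(\C\Gamma\), then
\(b(g)=R_{u_g}^{-1}\delta(u_g)\) satisfies
\(b(gg')=b(g)+\rho(u_g)b(g')\). For \(\delta=\delta_c\) we have
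\(b(g)=\rho(c_g)\), and for \(\delta=\delta_\xi\) we have
\(b(g)=(\rho(u_g)-1)\xi\).

(i) Let \(p\in M_n(L\Gamma)\) be the kernel projection of \(J\). Its
columns are the values at the generators of cocycles \(c^1,\dots,c^n\).
The entries of \(\Delta=J^*J/(1+\|J\|^2)\) are supported in a ball of some
radius \(r\). The Fej\'er polynomial
\[
 F_m(\sin^2\vartheta)=\Big(\frac{\sin m\vartheta}{m\sin\vartheta}\Big)^2
\]
has degree \(m-1\). It satisfies \(F_m(0)=1\) and
\(0\le F_m(x)\le\min(1,1/(m^2x))\) on \((0,1]\). The sum of the squared
moduli of the Fourier coefficients of \(p\) outside the ball of radius
\(mr\) is therefore at most
\[
 \|p-F_m(\Delta)\|_2^2\le\int_{(0,1]}\min(1,m^{-4}x^{-2})\,d\mu_\Delta(x).
\]
Since \(\sum_mm\min(1,m^{-4}x^{-2})\le C/x\), each \(c^i\) has finite
second moment. For an arbitrary derivation \(\delta\), the column
\(b=(b(g_i))_i\) satisfies \(\rho(J)b=0\), so \(b=\rho(p)b\). Thus
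\(\delta=\sum_i\delta_{c^i}(\cdot)b(g_i)\), and \(\delta\) extends by
Theorem~\ref{thm:cocycle}. It follows that \(H^1(L\Gamma,E)\) maps onto
\(H^1(\C\Gamma,E)\), which has dimension \(\beta_1^{(2)}(\Gamma)\)
\cite{CS,Thom}.

(ii) Let \(\partial\) be the column \((u_{g_i}-1)_i\). It has closed range
in \(\ell^2(\Gamma)^n\), because \(\Gamma\) is nonamenable. Let \(q\) be
its range projection. If \(\delta_c\) is inner, then \(\rho(1-q)\)
annihilates the column \((\rho(c_{g_i}))_i\). Hence \((c_{g_i})_i\) lies in
the range of \(\partial\), and \(c\) is a coboundary. So the given cocycle
extends to an outer derivation, and \eqref{eq:dichotomy} applies.

(iii) An icc hyperbolic group is nonamenable. Choose an Ahlfors regular
metric of dimension \(\nu<2\) in the conformal gauge of
\(\partial\Gamma\). We use the graph associated with this metric by Bourdon
and Pajot \cite[Section~2]{BP}. Its vertices at distance \(m\) from the
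root form a maximal \(\exp(-m)\)-separated subset of \(\partial\Gamma\).
There are \(O(\exp(\nu m))\) of them, and adjacent vertices near level
\(m\) are at distance \(O(\exp(-m))\) in \(\partial\Gamma\). There is a
quasi-isometry \(\varphi\) from \(\Gamma\) to this graph which induces the
identity on the boundary.

Let \(F\) be a nonconstant real Lipschitz function on \(\partial\Gamma\),
and put \(f=F\circ\varphi\). There are \(O(\exp(\nu m))\) elements \(h\)
with \(\varphi(h)\) at level \(m\). Each of them satisfies \(|h|=O(1+m)\)
and \(|f(hg)-f(h)|=O(\exp(-m))\) for \(g\in\Sigma\). Since \(\nu<2\), the
cocycle \(c_g(h)=f(h^{-1}g)-f(h^{-1})\) has finite second moment. If it
were a coboundary, \(f\) would differ from a constant by an \(\ell^2\)
function. This is impossible, since \(f\) has boundary values \(F\). Now
apply (ii).
\end{proof}

\section{Derivations of McDuff algebras}\label{sec:vanishing}

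Write \(\cR\) as an infinite tensor product of copies of \(M_2(\C)\). Let
\(\cR_k\) be the product of the first \(k\) factors. Put
\(\cR_\infty=\bigcup_k\cR_k\) and \(\cA=\bigcup_kQ\otimes\cR_k\). The rank
of an operator is the trace of its range projection. We shall write every
element in the norm closure of \(\cA\) as a sum of eight commutators and a
remainder. All the elements involved will be annihilated by a suitably
normalized derivation, for the reasons given in the next lemma.

\begin{lemma}\label{lem:small}
Let \(\delta:Q\bar\otimes\cR\to E\) be a derivation.

\textup{(a)} \(\rk\delta(a)\le2\rk a\) for every \(a\).

\textup{(b)} Suppose that \(p_1,\dots,p_m\) are projections of trace
\(1/m\) with sum \(1\), and that \(\delta(p_i)=0\). If \(a\) commutes with
every \(p_i\), then \(\rk\delta(a)\le1/m\).

\textup{(c)} There is \(\xi\in E\) such that \(\delta=\delta_\xi\) on
\(\cA\).
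\end{lemma}

\begin{proof}
Part (a) is due to Thom \cite[Section~4]{Thom}. It follows from
\(\delta(a)=L_p\delta(a)+R_a\delta(p)\), where \(p\) is the range
projection of \(a\). In (b), the vector \(\eta=\delta(a)\) satisfies
\(L_{p_i}\eta=R_{p_i}\eta\) for all \(i\). Hence
\(\eta=\sum_iL_{p_i}R_{p_i}\eta\), and this projection has trace \(1/m\).

For (c), the algebra \(\cR_k\) is a matrix algebra, so
\(\delta=\delta_{\xi_k}\) on \(\cR_k\) for some \(\xi_k\). The argument for
(b) shows that \(\rk(\xi_l-\xi_k)\le2^{-k}\) when \(l>k\). Thus \(\xi_k\)
converges in measure to some \(\xi\), and \(\delta-\delta_\xi\) vanishes on
\(\cR_\infty\). By (b) it also vanishes on \(Q\).
\end{proof}

From now on we assume that \(\delta\) vanishes on \(\cA\). All matrix
algebras below are unital subalgebras of \(\cR_\infty\), and so their sizes
are powers of two. A \emph{symmetry} is a self-adjoint unitary.

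A \emph{frame} of a matrix algebra \(F\) is an orthonormal basis of
symmetries \((u_g)_{g\in G}\), indexed by a vector space \(G\) over the
field with two elements, such that \(u_gu_{g'}\) is a scalar multiple of
\(u_{g+g'}\). Then \(u_gu_{g'}=(-1)^{\omega(g,g')}u_{g'}u_g\) for a
nondegenerate alternating form \(\omega\). Tensor products of Pauli
matrices give a frame, and a tensor product of frames is a frame. For a
subspace \(U\subset G\), let \(\mathcal F(U)\) be the algebra spanned by
the \(u_g\) with \(g\in U\).

\begin{lemma}\label{lem:step}
Let \(F,K,T\) be commuting matrix algebras. Let \((u_g)_{g\in G}\) be a
frame of \(F\), and let \(U,V\subset G\) be subspaces with \(U\cap V=0\).
Suppose that \(T\cong M_2(\C)^{\otimes2m}\), where \(m\ge2\) is even. For
\(1\le i\le m\), let \(g_i\in G\) and \(h_i\in Q\otimes K\), and let
\(\gamma_i\in T\) be pairwise anticommuting symmetries.

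Then there are a frame of \(F\otimes K\otimes T\) extending the given one,
subspaces \(U^+\supsetneq U\) and \(V^+\supsetneq V\) of its index space
with \(U^+\cap V^+=0\), and elements \(a\in Q\otimes\mathcal F(U^+)\) and
\(b\in\mathcal F(V^+)\) such that
\[
 [a,\mathcal F(V)]=0,\qquad [b,Q\otimes\mathcal F(U)]=0,\qquad
 [a,b]=\sum_iu_{g_i}h_i\gamma_i .
\]
Moreover \(\|a\|\le m\max_i\|h_i\|\) and \(\|b\|\le m\).
\end{lemma}

\begin{proof}
Since \(m\) is even, the \(\gamma_i\) generate a full matrix algebra, and
any two such families in \(T\) are unitarily conjugate. We may therefore
identify \(T\) with \(M_2(\C)^{\otimes2m}\) so that
\(\gamma_i=Z_1\cdots Z_{i-1}X_i\), where \(X_i,Z_i\) are Pauli matrices in
the \(i\)th factor. Then \(Z_l\) anticommutes with \(\gamma_i\) if
\(l=i\), and commutes with it otherwise. Give \(T\) its Pauli frame and
\(K\) any frame, with index space \(G_K\).

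Because \(U\cap V=0\), we have \(G=V^\perp+U^\perp\). Write
\(g_i=g_i'+g_i''\), with \(g_i'\in V^\perp\) and \(g_i''\in U^\perp\). Put
\[
 \zeta_i=Z_{m+i}Z_i\prod_{l=1}^mZ_l^{\,\omega(g_i',g_l'')},\qquad
 a_i=\tfrac12u_{g_i'}h_i\zeta_i,\qquad
 b_i=u_{g_i'}u_{g_i}\zeta_i\gamma_i .
\]
The factor \(u_{g_l'}u_{g_l}\) is a multiple of \(u_{g_l''}\). When \(a_i\)
is moved past \(b_l\), the sign \((-1)^{\omega(g_i',g_l'')}\) occurs once
in \(F\) and once in \(T\). There is one further sign exactly when \(i=l\).
Thus \([a_i,b_l]=0\) for \(i\ne l\), and
\([a_i,b_i]=2a_ib_i=u_{g_i}h_i\gamma_i\). Take \(a=\sum_ia_i\) and
\(b=\sum_ib_i\). The commutation relations and the norm bounds follow.

Let \(z_i,c_i\) be the frame indices of \(\zeta_i,\gamma_i\). These \(2m\)
vectors are linearly independent. Define
\[
 U^+=U+G_K+\operatorname{span}(g_i'+z_i),\qquad
 V^+=V+\operatorname{span}(g_i''+z_i+c_i).
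\]
Consider the \(T\)-component of a vector in \(U^+\cap V^+\). Independence
forces all coefficients in both spans to vanish. The vector then lies in
\((U+G_K)\cap V=0\).
\end{proof}

Iterating this lemma produces series whose terms are written in the current
frame and carry distinct symmetries \(\gamma_i\). Using two such series,
with different frames, removes these restrictions.

\begin{lemma}\label{lem:series}
Let \(\C\ne F_0\subset F_1\subset\cdots\) be matrix algebras with
\(F_j=F_{j-1}\otimes K_j\otimes T_j\), where \(d_j=\dim F_{j-1}\) and
\(T_j\cong M_2(\C)^{\otimes2d_j^2}\). Let \(\gamma_j\in T_j\) be
symmetries of trace zero, and let
\(h_j\in Q\otimes F_{j-1}\otimes K_j\). If
\(\sum_j2^jd_j^5\|h_j\|<\infty\), then \(\delta(\sum_jh_j\gamma_j)=0\).
\end{lemma}

\begin{proof}
Fix \(j\), and let \((e_\mu)\) be an orthonormal basis of \(F_{j-1}\)
consisting of symmetries. Write \(h_j=\sum_\mu e_\mu h_{j\mu}\), where
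\(h_{j\mu}\in Q\otimes K_j\) and \(\|h_{j\mu}\|\le\|h_j\|\). The real
Hilbert space \(\mathcal H=(F_{j-1})_{\sa}\otimes(F_{j-1})_{\sa}\) has
dimension \(d_j^2\). It contains the unit vector
\(f=d_j^{-1/2}\sum_\mu e_\mu\otimes e_\mu\). Choose a Clifford map
\(\gamma:\mathcal H\to(T_j)_{\sa}\), that is, a linear map with
\(\gamma(v)^2=|v|^2\). All symmetries of trace zero in \(T_j\) are
conjugate, so we can arrange that \(\gamma(f)=\gamma_j\). Put
\begin{equation}\label{eq:clifford}
 y_j=\tfrac12d_j^{1/2}\sum_{\nu,\mu}e_\nu\,h_{j\mu}\,\gamma(e_\nu\otimes e_\mu).
\end{equation}
Since \(\gamma_j\gamma(v)\gamma_j=2\langle v,f\rangle\gamma_j-\gamma(v)\),
we have
\[
 y_j+\gamma_jy_j\gamma_j=h_j\gamma_j .
\]
The second summand also has the form \eqref{eq:clifford}, for the Clifford
map \(\gamma_j\gamma(\cdot)\gamma_j\). It therefore suffices to prove that
\(\delta(\sum_jy_j)=0\) for an arbitrary choice of Clifford maps.

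The sum over \(\nu\) in \eqref{eq:clifford} does not depend on the
orthonormal basis of \((F_{j-1})_{\sa}\) used for that index. So we may
compute it in any frame \((u_g)\) of \(F_{j-1}\). The \(d_j^2\) elements
\(\gamma(u_g\otimes e_\mu)\) are then pairwise anticommuting symmetries,
and Lemma~\ref{lem:step} applies. Start with any frame of \(F_0\) and with
\(U_0=V_0=0\). We obtain compatible frames, strictly increasing subspaces
\(U_j,V_j\), and elements \(a_j\in Q\otimes\mathcal F(U_j)\) and
\(b_j\in\mathcal F(V_j)\) with
\[
 [a_j,\mathcal F(V_{j-1})]=0,\qquad
 [b_j,Q\otimes\mathcal F(U_{j-1})]=0,\qquad [a_j,b_j]=y_j .
\]
After reciprocal rescaling, \(\|b_j\|\le2^{-j}\) and
\(\|a_j\|\le2^jd_j^5\|h_j\|\). Thus \(a=\sum_ja_j\) and \(b=\sum_jb_j\)
converge in norm. We have \([a_j,b_l]=0\) for \(j\ne l\), and so
\([a,b]=\sum_jy_j\).

Since \(\dim V_j\ge j\), the space \(V_j\) has an isotropic subspace of
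dimension \(r\ge j/2\). Its frame elements span an abelian algebra with
\(2^r\) minimal projections of equal trace. These projections commute with
\(\sum_{l>j}a_l\). By Lemma~\ref{lem:small}(b),
\[
 \rk\delta(a)=\rk\delta\Big(\sum_{l>j}a_l\Big)\le2^{-j/2}
\]
for every \(j\). Hence \(\delta(a)=0\). The same argument with \(U_j\)
gives \(\delta(b)=0\), and so \(\delta([a,b])=0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
By the noncommutative Lusin theorem \cite[Theorem~2.7.3]{Ped}, every
element of \(Q\bar\otimes\cR\) differs from an element of the norm closure
of \(\cA\) by an operator of arbitrarily small rank. In view of
Lemma~\ref{lem:small}(a), it suffices to prove that \(\delta(x)=0\) for
\(x\) in this norm closure.

Put \(k_{-1}=k_0=1\). We choose \(x_j\in\cA\) for \(j\ge0\), and integers
\(k_j',k_j\) for \(j\ge1\), inductively. First choose \(x_j\) with
\[
 \|x-x_j\|\le16^{-j}4^{-5k_{j-1}}.
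\]
If \(j\ge1\), choose \(k_j'\ge k_{j-1}\) with
\(x_{j-1},x_j\in Q\otimes\cR_{k_j'}\), and put \(k_j=k_j'+j+2d_j^2\),
where \(d_j=4^{k_{j-2}}=\dim\cR_{k_{j-2}}\). Then
\(x=x_0+\sum_{j\ge1}h_j\), where \(h_j=x_j-x_{j-1}\) satisfies
\begin{equation}\label{eq:decay}
 \|h_j\|\le32\cdot16^{-j}d_j^{-5}.
\end{equation}
Write \(\cR_{k_j}=\cR_{k_j'}\otimes C_j\otimes T_j\), with
\(C_j=M_2(\C)^{\otimes j}\) and \(T_j=M_2(\C)^{\otimes2d_j^2}\). Choose a
symmetry \(\gamma_j\in T_j\) of trace zero.

It remains to remove the factors \(\gamma_j\) from Lemma~\ref{lem:series}.
Let \(m=2^j\), and let \(q_1,\dots,q_m\) be minimal projections of \(C_j\)
with sum \(1\). Put \(p_{2i-1}=q_i(1+\gamma_j)/2\) and
\(p_{2i}=q_i(1-\gamma_j)/2\). Choose a unitary \(w_j\in C_j\otimes T_j\)
with \(w_jp_iw_j^*=p_{i+1}\), the indices being taken modulo \(2m\).
Separate the odd and even indices in the identity
\(\sum_{i=1}^{2m-1}i(p_i-p_{i+1})=1-2m\,p_{2m}\). This gives
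\begin{equation}\label{eq:unit}
 1=c_j'\gamma_j+w_jc_j''\gamma_jw_j^*+2^{j+1}r_j,
\end{equation}
where \(c_j'=\sum_{i\le m}(2i-1)q_i\), \(c_j''=\sum_{i<m}2i\,q_i\), and
\(r_j=p_{2m}\). The elements \(c_j',c_j''\in C_j\) have norm at most
\(2^{j+1}\), and \(\tau(r_j)=2^{-j-1}\).

Apply Lemma~\ref{lem:series} to the even indices \(j\), and separately to
the odd indices. In each case use the inclusions
\(\cR_{k_{j-2}}\subset\cR_{k_j}\), and include \(C_j\) in \(K_j\). The
summability condition follows from \eqref{eq:decay}. We obtain
\(\delta(\sum_jh_jc_j'\gamma_j)=0\). Now replace \(C_j,T_j,\gamma_j\) by
their conjugates under \(w_j\), which commutes with
\(Q\otimes\cR_{k_j'}\). The same argument gives
\(\delta(\sum_jh_jw_jc_j''\gamma_jw_j^*)=0\).

Finally, the series \(\sum_j2^{j+1}h_jr_j\) converges in norm. Its terms
lie in \(\cA\), and its tail after the \(l\)th term has rank at most
\(2^{-l-1}\). By Lemma~\ref{lem:small}(a), \(\delta\) annihilates its sum.
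Multiplying \eqref{eq:unit} by \(h_j\) and summing over \(j\) yields
\(\delta(x)=0\).
\end{proof}

\end{document}
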